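# Graphic Matroid Intersection in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

Given two matroids on a common ground set of $n$ elements, the matroid intersection problem asks for a largest set that is independent in both. Let $r$ be its size. For graphic matroids the best known running time has been $\tilde O(n\sqrt r)$, due to Gabow and Xu in 1989. This is also the number of rank queries that Chakrabarty, Lee, Sidford, Singla and Wong use for general matroids.

We give a deterministic $n^{1+o(1)}$-time algorithm for graphic and cographic matroids, by a reduction to $O(\log^2 n)$ maximum flow computations. The result extends to laminar matroids, transversal matroids, gammoids, and unions of all of these.

One of our two ingredients applies to arbitrary matroids. It rounds a fractional solution, given by convex combinations of bases, with no loss in cardinality and with a nearly linear number of rank queries.

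## 1 Introduction

A matroid $\mathcal M=(V,\mathcal I)$ is a finite set $V$ with a nonempty family $\mathcal I$ of *independent* subsets. The family is closed under taking subsets, and the smaller of two independent sets can always be extended by an element of the larger. In the *graphic* matroid of a graph, the elements are the edges and the independent sets are the forests. Its dual is the *cographic* matroid.

The *matroid intersection* problem is to find a largest common independent set of two matroids $\mathcal M_1,\mathcal M_2$ on $V$. We write $n=|V|$ and let $r$ be the optimum. Graphic instances include bipartite matching, finding a spanning tree whose edges have distinct colors, and finding a common spanning tree of two graphs.

Chakrabarty, Lee, Sidford, Singla and Wong [CLSSW19] solve the general problem with $O(n\sqrt r\log n)$ rank queries. The factor $\sqrt r$ counts phases of shortest augmenting paths, as in the Hopcroft–Karp algorithm. For bipartite matching this factor has been removed by almost-linear time maximum flow [CKL+22, BCK+23]. For graphic matroids it has remained. To our knowledge the $\tilde O(n\sqrt r)$ bound of Gabow and Xu [GX89, GX96] has not been improved, even for the colorful spanning tree problem.

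This leads to the question: *is matroid intersection as easy as maximum flow when the constraint is acyclicity?* We show that it is.

**Theorem 1.** *Let each of $\mathcal M_1,\mathcal M_2$ be the graphic or cographic matroid of a given graph with $n$ edges. A deterministic algorithm finds a largest common independent set, and a set $Z$ minimizing $\mathsf{rank}_1(Z)+\mathsf{rank}_2(V\setminus Z)$, in $n^{1+o(1)}$ time. It computes $O(\log^2 n)$ maximum flows in networks with $O(n\log n)$ arcs and spends $\tilde O(n)$ further time.*

Since bipartite matching is a special case, any better bound would also be a better bound for matching.

**Other matroids.** Call the direct sum of a graphic and a cographic matroid *graph-based*. A *presentation* of a matroid on $V$ consists of a graph-based matroid on a set $S$, given by its graphs, and a digraph with integer capacities that has $S$ and $V$ as disjoint sets of nodes. A set $I\subseteq V$ is independent if an integral flow can deliver one unit to each node of $I$ while drawing one unit from each node of an independent subset of $S$. The size of the presentation is its number of nodes and arcs.

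Partition matroids, laminar matroids, transversal matroids and gammoids have presentations of linear size in their usual descriptions. There the matroid on $S$ is free, that is, the graphic matroid of a forest. A union of presented matroids is presented by joining the copies of each element to a common node.

**Theorem 2.** *Given presentations of two matroids on $V$ of total size $s$, a largest common independent set can be found deterministically in $s^{1+o(1)}$ time.*

For example, a largest union of $k$ forests in a graph with $n$ edges can be found in $(kn)^{1+o(1)}$ time.

**The rank oracle.** The last step of our algorithm works for all matroids.

**Theorem 3.** *Let $\mathcal M_1,\mathcal M_2$ be arbitrary matroids of rank at most $R$, where $R\ge2$. Let $x_i$ be a given convex combination of at most $k$ bases of $\mathcal M_i$. A deterministic algorithm finds a common independent set of size at least*
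$$\Big\lfloor \sum_{v\in V}\min\{x_1(v),x_2(v)\}\Big\rfloor$$
*using $O(kR\log^2(kR))$ rank queries.*

In particular, suppose $V$ comes with a partition into $k$ bases of each matroid. Then $O(n\log^2 n)$ rank queries find a common basis. This is the matroid analogue of near-linear time perfect matching in regular bipartite graphs.

**What is not proved.** We do not improve the worst-case oracle complexity of general matroid intersection, and we do not treat weights.

### 1.1 Our Techniques

**The obstacle.** Augmenting path algorithms search the exchange graph of the current solution. One cannot simply compute a maximum flow in this graph, because exchanges that are valid separately need not be valid together. Edges inserted into a spanning tree may close a cycle with each other. A flow with many long paths can contain such a conflict on every path.

**Exchange networks.** For a spanning forest we build $O(\log n)$ sparse networks from a centroid decomposition. Any flow in one network is a valid simultaneous exchange. Taken together, the networks have enough capacity across every cut to carry the best possible improvement.

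One maximum flow in their union therefore gives $O(\log n)$ new forests, one per network. The *average* of these forests closes an $\Omega(1/\log n)$ fraction of the gap to the optimum.

**Rounding by Euler trails.** Repeating this step on the average would multiply the number of forests in every phase, so we first return to a single forest. We pair up the bases and merge each pair by exchanges. Each exchange moves a unit of imbalance from one element to another, and a parity argument shows that the unit can keep moving until it returns to its start.

This halves the number of bases without harming the objective. It needs no global search, since each exchange is found by one binary search.

### 1.2 Related Works

Polynomial algorithms for matroid intersection go back to Edmonds [Edm70]. Cunningham [Cun86] introduced phases, and [CLSSW19] implemented them with binary search. With an independence oracle, Blikstad [Bli21] uses $\tilde O(nr^{3/4})$ queries. Nearly linear bounds are known for $(1-\epsilon)$-approximation [BT25, HK26]. The dynamic rank oracle of Blikstad, Mukhopadhyay, Nanongkai and Tu [BMNT23] gives $\tilde O(n\sqrt r)$ time for many concrete matroids at once.

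Graphic intersection was studied by Gabow and Stallmann [GS85] and by Gabow and Xu. The closest earlier result is due to Arkhipov and Kolmogorov [AK24]. For fixed $k$, they find a largest union of $k$ forests of a single graph in almost-linear time.

Several of our ideas have predecessors.

- Axiotis, Karczmarz, Mukherjee, Sankowski and Vladu [AKM+21] minimize sums of submodular functions of small support by repeatedly approximating a residual function with a cut function and computing a flow. Our outer loop follows this plan.
- Halving along Euler trails is Gabow's technique for bipartite graphs [Gab76]. Halving with multiplicities follows Alon [Alo03].
- Merging two bases by exchanges is the step in the swap rounding of Chekuri, Vondrák and Zenklusen [CVZ10]. Ene and Nguyen [EN19] implemented it for forests in polylogarithmic time.

To our knowledge, the exchange networks for forests and the lossless halving across two matroids are new.

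## 2 Preliminaries

### 2.1 Notation

**Sets.** We write $X+Y$ and $X-Y$ for union and difference, and identify an element with its singleton. For a vector $y$, put $y(Z)=\sum_{u\in Z}y(u)$, $y^+=\max\{y,0\}$ and $y^-=\max\{-y,0\}$. The notation $\tilde O$ hides polylogarithmic factors.

**Matroids.** The bases of the dual $\mathcal M^*$ are the complements of the bases of $\mathcal M$. The bases of a graphic matroid are the spanning forests, which contain a spanning tree of each component. For a basis $B$ of a matroid on $E$ and a set $X\subseteq E$, let
$$h_B(X)=\mathsf{rank}(X)-|B\cap X|\ \ge 0 .$$

**Matroid flow.** We use a form of Fujishige's independent flow problem [Fuj78]. An *instance* consists of:

- a loopless digraph $(U,A)$, with capacities $c\in\mathbb Z_{\ge0}^A$ and supplies $b\in\mathbb Z^U$;
- a matroid $\mathcal M$ on a set $E$;
- a map $\pi:E\to U$ that attaches each element to a node.

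A *$k$-solution* is a list of bases $B_1,\dots,B_k$ together with an integral $\varphi$ satisfying $0\le\varphi\le kc$. Each basis element absorbs one unit at its node, so the *excess* at $u$ is
$$\mathrm{ex}(u)=k\,b(u)-\sum_{i=1}^k|B_i\cap\pi^{-1}(u)|+\varphi(\text{arcs entering }u)-\varphi(\text{arcs leaving }u).$$
The *cost* is $\mathrm{ex}^+(U)$. A *solution* is a 1-solution, and the goal is to find a solution of minimum cost.

**The intersection instance.** Given $\mathcal M_1,\mathcal M_2$ on $V$, take $U=V$, $A=\emptyset$ and $b\equiv1$. Let $\mathcal M=\mathcal M_1\oplus\mathcal M_2^*$ on two copies of $V$, and attach both copies of $v$ to the node $v$.

A basis of $\mathcal M$ is a pair $(F_1,V-F_2)$, where $F_i$ is a basis of $\mathcal M_i$. Its excess vector is $\mathbf 1_{F_2}-\mathbf 1_{F_1}$. Hence a $k$-solution whose bases of $\mathcal M_i$ have average $x_i$ has cost
$$k\Big(\mathsf{rank}(\mathcal M_2)-\sum_{v}\min\{x_1(v),x_2(v)\}\Big).\tag{1}$$
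Every common independent set extends to a basis of each matroid. So a solution of minimum cost gives a largest common independent set, namely $F_1\cap F_2$.

### 2.2 Matroid Theory and Algorithmic Tools

**Fact 4.** *Let $B$ be a basis of a matroid on $E$.*

1. *For $e\notin B$, the set $B+e$ contains a unique circuit. The set $B+e-f$ is a basis exactly when $f$ lies on this circuit.*
2. *Let $h^*_{E-B}$ be defined in the dual matroid. Then $h^*_{E-B}(X)=h_B(E-X)$.*

Part 2 follows from the formula $\mathsf{rank}^*(X)=|X|+\mathsf{rank}(E-X)-|B|$.

**Fact 5** (Maximum flow [BCK+23]). *In a digraph with $m$ arcs and polynomially bounded integer capacities, an integral maximum flow can be found deterministically in $m^{1+o(1)}$ time.*

**Fact 6** (Dynamic trees [ST83]). *A forest on $n$ vertices can be maintained under links and cuts, with connectivity queries and queries for the length or the $i$-th vertex or edge of the path between two vertices, in $O(\log n)$ amortized time per operation.*

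The path queries use the standard augmentation by subtree sizes.

## 3 Finding Exchanges via Binary Search

The rounding procedure accesses the matroid through one operation.

> $\texttt{Exchange}(B,B',e)$: given bases $B,B'$ and $e\in B'-B$, find $f\in B-B'$ such that $B+e-f$ is a basis, and replace $B$ by $B+e-f$.

Such an $f$ exists because the circuit in $B+e$ is not contained in $B'$.

For a dual matroid, write $B=E-F$ and $B'=E-F'$. The operation then takes $e\in F-F'$ and asks for $f\in F'-F$ such that $F-e+f$ is a basis of the original matroid. In a direct sum we work in the summand containing $e$.

### 3.1 Exchanges using a Rank Oracle

The next lemma uses the two binary searches of [CLSSW19, Section 3].

**Lemma 7.** *Let $\mathcal M$ have rank at most $R$. Then $\texttt{Exchange}$ in $\mathcal M$ or in $\mathcal M^*$ takes $O(\log R)$ rank queries to $\mathcal M$.*

*Proof.* For $\mathcal M$, maintain a set $C\subseteq B-B'$ that meets the circuit in $B+e$, starting with $C=B-B'$. A subset $C'\subseteq B$ meets the circuit exactly when $B+e-C'$ is independent. So one query finds a half of $C$ that still meets it.

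For $\mathcal M^*$, maintain $C\subseteq F'-F$ with $\mathsf{rank}(F-e+C)=|F|$. We can start with $C=F'-F$, because then $F-e+C\supseteq F'$. The condition says that $C$ has an element outside the span of $F-e$, so one query again finds a half of $C$ that satisfies it.

In both cases we stop when $C=\{f\}$. ∎

### 3.2 Exchanges using Dynamic Trees

**Lemma 8.** *Let $B,B'$ be bases of a graph-based matroid on $n$ elements. After $\tilde O(n)$ preprocessing, each call to $\texttt{Exchange}$ on this pair, in either order, takes $O(\log^2 n)$ amortized time.*

*Proof.* Store the corresponding spanning forests in dynamic trees. Let $T,T'$ be spanning forests of a graph and let $e=xy\in T-T'$. We find $f\in T'-T$ such that both $T-e+f$ and $T'+e-f$ are spanning forests. The first conclusion implements the cographic operation. The second implements the graphic operation, with $B=T'$ and $B'=T$.

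Temporarily cut $e$ from $T$. The path in $T'$ from $x$ to $y$ starts in the component of $x$ in $T-e$ and ends in that of $y$. Binary search on this path finds an edge $f$ with one end in each of these two components.

Then $T-e+f$ is a spanning forest. Also $f\notin T-e$ and $f\ne e$, so $f\in T'-T$. Since $f$ lies on the path in $T'$ between the ends of $e$, the set $T'+e-f$ is a spanning forest too. The search and the update use $O(\log n)$ dynamic tree operations. ∎

## 4 Rounding via Euler Trails

In this section the matroid is arbitrary. Section 4.1 turns a $k$-solution into a $k/2$-solution of at most half the cost. Section 4.2 deduces Theorem 3.

### 4.1 Halving a Solution

Let $k$ be even, and group the bases of a $k$-solution into pairs $(B_{2i-1},B_{2i})$.

Add a new node $z$ that takes up the excess. If $\mathrm{ex}(u)>0$, add an arc $(u,z)$ with flow $\mathrm{ex}(u)$. If $\mathrm{ex}(u)<0$, add an arc $(z,u)$ with flow $-\mathrm{ex}(u)$. Now every node of $U$ is balanced, and the cost equals the flow entering $z$.

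The *odd items* at a node $u$ are:

- the arcs incident with $u$ that carry an odd flow;
- the pairs $(i,e)$ such that $\pi(e)=u$ and $e$ lies in exactly one of $B_{2i-1},B_{2i}$.

A *move* from $u$ uses an odd item at $u$ to send a token to some node.

- For an odd arc $(u,v)$, increase its flow by one. The token goes to $v$.
- For an odd arc $(v,u)$, decrease its flow by one. The token goes to $v$.
- For an odd item $(i,e)$, let $B$ be the basis of pair $i$ that lacks $e$, and let $B'$ be the other one. Call $\texttt{Exchange}(B,B',e)$. The token goes to $\pi(f)$.

A *trail* from $u$ makes moves until the token first returns to $u$.

> **Algorithm 1:** $\texttt{Halve}$
>
> **Input:** a $k$-solution, with $k$ even.
>
> 1. Add $z$ and its arcs.
> 2. While some arc entering $z$ is odd, run a trail from $z$ whose first move uses that arc.
> 3. While some node has an odd item, run a trail from that node.
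> 4. Return $B_2,B_4,\dots,B_k$ and the flow $\varphi/2$ on $A$.

**Lemma 9** (Halving). *$\texttt{Halve}$ returns a $k/2$-solution whose cost is at most half the cost of its input. It makes $\sum_i|B_{2i-1}-B_{2i}|$ calls to $\texttt{Exchange}$ and spends $O(k|E|+|U|+|A|)$ further time.*

*Proof.* We first check that each node has an even number of odd items. For $u\in U$ this is the balance equation at $u$ modulo 2, because $kb(u)$ is even. The total over all nodes is also even: each odd arc is counted twice, and two bases have a symmetric difference of even size. So the count at $z$ is even as well.

Each move removes one odd item at its departure node and one at its arrival node, and creates none. For arcs this is clear. After an exchange, $e$ lies in both bases of the pair and $f$ lies in neither, so exactly the items $(i,e)$ and $(i,f)$ disappear.

Whenever the token is away from the start of its trail, its current node has therefore lost an odd number of items during that trail. Hence another move is available. The number of items decreases, so the trail returns to its start. At that time all counts are even again.

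Each move also transfers one unit of excess from its departure node to its arrival node. Indeed, an exchange absorbs one more unit at $\pi(e)$ and one fewer at $\pi(f)$. So a completed trail leaves every node of $U$ balanced.

Flows remain feasible. Only odd flows change, each changes by one, and the bounds $0$ and $kc(a)$ are even.

Now consider the flow entering $z$. A trail in line 2 decreases it by one in the first move. The trail meets $z$ again only in its last move, which increases this flow by at most one. In line 3 no arc entering $z$ is odd, so none of these arcs changes. Thus the cost does not increase.

At the end all flows are even and $B_{2i-1}=B_{2i}$ for every $i$. Line 4 therefore divides every excess by two.

Finally, each exchange reduces one of the numbers $|B_{2i-1}-B_{2i}|$ by one, and each arc is used at most once. Keeping a list of the odd items at each node gives the time bound. ∎

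### 4.2 Rounding with a Rank Oracle

*Proof of Theorem 3.* Let $t=\lceil\log_2(2kR)\rceil$. In each convex combination, round every coefficient down to a multiple of $2^{-t}$ and give the missing weight to one basis. The coordinates of $x_i$ decrease by less than $kR2^{-t}\le1/2$ in total. So $\sum_v\min\{x_1(v),x_2(v)\}$ decreases by less than one.

We now have $2^t$ bases of each matroid, counted with multiplicity. Arrange both lists with equal bases consecutive and match them position by position. This gives a $2^t$-solution of the intersection instance with at most $2k$ distinct bases, which we call *original*.

Apply $\texttt{Halve}$ $t$ times. By Lemma 9 and (1), the resulting set $F_1\cap F_2$ has size greater than $\sum_v\min\{x_1(v),x_2(v)\}-1$, where $x_1,x_2$ are the input vectors. Its size is an integer, so it meets the required bound.

To count queries, in each application pair copies of the same original basis with each other as far as possible. Such pairs need no exchanges and remain original. Pair the remaining bases arbitrarily.

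If the list contains $y$ non-original bases, there are at most $(2k+y)/2$ remaining pairs, and each produces one non-original basis. By induction $y\le2k$ throughout, so each application has at most $2k$ pairs that need work.

Two bases of $\mathcal M_1\oplus\mathcal M_2^*$ satisfy $|B-B'|\le2R$. By Lemma 7 the total number of queries is $O(t\,kR\log R)$. ∎

## 5 Exchange Networks

In this section we describe the simultaneous exchanges of a spanning forest, up to a logarithmic factor, by sparse flow networks. Section 5.1 states what is needed, and Section 5.2 gives the construction.

### 5.1 Covers

**Definition 10** (Exchange Network). Let $B$ be a basis of a matroid on $E$. An *exchange network* for $B$ is a digraph $H$ whose nodes are the elements of $E$, called *terminals*, and some *internal* nodes. It must satisfy two conditions.

1. Each terminal $e$ is incident with at most one arc. This arc leaves $e$ if $e\notin B$ and enters $e$ if $e\in B$.
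2. If a collection of arc-disjoint paths has start set $P\subseteq E-B$ and end set $Q\subseteq B$, then $B+P-Q$ is a basis.

For $X\subseteq E$, let $\nu_H(X)$ be the maximum number of arc-disjoint paths in $H$ from $X-B$ to $B-X$.

**Definition 11** (Cover). Exchange networks $H_1,\dots,H_\alpha$ for $B$ form a *cover of width $\alpha$* if
$$\sum_{j=1}^{\alpha}\nu_{H_j}(X)\ \ge\ h_B(X)\qquad\text{for all }X\subseteq E.$$

**Lemma 12.** *Reversing all arcs turns a cover for $B$ into a cover for $E-B$ in the dual matroid. Covers of width at most $\alpha$ for two matroids give a cover of width $\alpha$ for their direct sum.*

*Proof.* The complement of $B+P-Q$ is $(E-B)+Q-P$, so the reversed digraphs are exchange networks for the dual. The paths counted by $\nu(X)$ in a reversed network are the reversals of those counted by $\nu(E-X)$ in the original. Fact 4(2) then gives the cover inequality.

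For a direct sum, pad both covers with arcless networks and take the disjoint union of their $j$-th networks for each $j$. Condition 2 holds separately in each summand, and both $\nu$ and $h_B$ add. ∎

### 5.2 A Cover for Spanning Forests

Let $T$ be a spanning forest of a graph with edge set $E$, where $|E|=n$. Isolated vertices are discarded.

**Clusters.** The clusters of level 1 are the components of $T$. In each cluster $C$, choose a *centroid*: a vertex $c$ such that each component of $C-c$ has at most half the vertices of $C$. These components are the *branches* of $C$, and they are clusters of the next level. There are $O(\log n)$ levels, and clusters of the same level are vertex-disjoint.

Each non-loop edge $p\notin T$ *belongs* to the smallest cluster containing both its ends. Either its ends lie in different branches of that cluster, or one end is the centroid.

**The networks.** Fix an order of the branches of every cluster. For each level we build two networks, one using these orders and one using their reversals.

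Fix a level and one of the two choices. Consider a cluster $C$ of that level, with centroid $c$.

For $v\in C-c$, let $q_v$ be the first edge on the tree path from $v$ to $c$. For an edge $p$ belonging to $C$, its *tail* is the end in the earlier branch. If one end of $p$ is $c$, its tail is the other end.

The network has internal nodes $v^{\rm in}$ and $v^{\rm out}$ for each $v\in C-c$, and the following arcs:

- $p\to a^{\rm in}$, for each edge $p$ belonging to $C$, where $a$ is the tail of $p$;
- $v^{\rm in}\to v^{\rm out}$ and $v^{\rm out}\to q_v$;
- $v^{\rm out}\to w^{\rm in}$, if the other end $w$ of $q_v$ is not $c$.

A path between terminals thus starts at a non-tree edge, walks from its tail toward the centroid, and exits at a tree edge. Arc-disjoint paths visit disjoint sets of tree vertices, because visiting $v$ uses the arc $v^{\rm in}\to v^{\rm out}$.

**Lemma 13** (Valid Exchanges). *Each of these digraphs is an exchange network for $T$.*

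*Proof.* Condition 1 holds because the clusters of one level are disjoint and the edges $q_v$ in a cluster are distinct.

For condition 2, take arc-disjoint paths with start set $P$ and end set $Q$. Let $T'=T+P-Q$. We show that in each cluster $C$ of the level, every vertex is connected to the centroid $c$ in $T'$. We use induction on the branches, from last to first.

Let $v\in C-c$, and follow the tree path from $v$ toward $c$. If it contains no edge of $Q$, we are done. Otherwise let $q_w$ be its first edge in $Q$. Then $v$ is connected to $w$ in $T-Q$.

The network path that ends at $q_w$ starts at some $p\in P$. It visits the tree vertices from the tail $a$ of $p$ up to $w$. No vertex $u\ne w$ among these has $q_u\in Q$, since the network path ending at $q_u$ would also visit $u$. So $a$ is connected to $w$ in $T-Q$.

The vertices $v,w,a$ lie in the same branch. The edge $p\in T'$ joins $a$ either to $c$ or to a vertex of a later branch, which is connected to $c$ by induction. Hence $v$ is connected to $c$.

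Each edge of $Q$ lies inside a cluster of the level, so its ends remain connected in $T'$. Therefore $T'$ has the same components as $T$. Since $|P|=|Q|$, it also has the same number of edges, and so it is a spanning forest. ∎

**Lemma 14** (Enough Capacity). *The networks of all levels and both orders form a cover for $T$.*

*Proof.* Fix $X\subseteq E$ and one network $H$. For each edge $p\in X-T$ that has an arc in $H$, start at its tail and walk toward the centroid along edges of $X$ for as long as possible. Either the walk reaches the centroid, or it stops at a vertex $w$ with $q_w\notin X$. Let $W_H$ be the set of these stopping vertices.

Choose one such edge $p$ for each $w\in W_H$. Walks with different stopping vertices are vertex-disjoint, because each visited vertex determines the rest of the walk. They give arc-disjoint paths in $H$ from $X-T$ to the terminals $q_w\in T-X$. Thus
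$$\nu_H(X)\ge|W_H|.$$

Now form an auxiliary graph on the same vertices. It contains $T\cap X$ and, for every $H$ and every $w\in W_H$, one new edge from $w$ to the centroid of its cluster in $H$.

Let $p\in X-T$ be a non-loop edge, belonging to a cluster with centroid $c$. Each end of $p$ other than $c$ is its tail under one of the two orders. By construction that end is connected to $c$ in the auxiliary graph.

So the ends of every edge of $X$ are connected in the auxiliary graph. The rank of $X$ is then at most the number of edges of that graph:
$$\mathsf{rank}(X)\le|T\cap X|+\sum_H|W_H|\le|T\cap X|+\sum_H\nu_H(X).\qquad∎$$

**Corollary 15.** *For any basis of a graph-based matroid on $n$ elements, a cover of width $O(\log n)$ with $O(n\log n)$ nodes and arcs in total can be built in $O(n\log n)$ time.*

*Proof.* At each level, the centroids, branches and networks take $O(n)$ time to compute. Apply Lemmas 12, 13 and 14. ∎

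## 6 Exact Algorithm using Maximum Flow

We now combine the two ingredients. Section 6.1 shows that one maximum flow, followed by rounding, closes a fixed fraction of the gap. Sections 6.2 and 6.3 prove Theorems 1 and 2.

### 6.1 One Phase

Let $(B,\varphi)$ be a solution with excess vector $\mathrm{ex}$. Let $H_1,\dots,H_\alpha$ be a cover for $B$, and let $k$ be the least power of two with $k\ge\alpha$.

The *phase network* has the nodes $U$, a source $\sigma$ and a sink $\tau$. It also has the following arcs and nodes:

- for each $u\in U$, an arc $(\sigma,u)$ of capacity $k\,\mathrm{ex}^+(u)$ and an arc $(u,\tau)$ of capacity $k\,\mathrm{ex}^-(u)$;
- for each $a\in A$, a forward arc of capacity $k(c(a)-\varphi(a))$ and a backward arc of capacity $k\varphi(a)$;
- a copy of each $H_j$ with unit capacities and its own internal nodes, in which each terminal $e$ is identified with $\pi(e)$.

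> **Algorithm 2:** $\texttt{Phase}$
>
> **Input:** a solution $(B,\varphi)$ and a cover for $B$.
>
> 1. Compute an integral maximum flow $\psi$ in the phase network. Let $\mu$ be its value.
> 2. For $j\le\alpha$, let $P_j\subseteq E-B$ and $Q_j\subseteq B$ be the terminals whose arcs in $H_j$ carry flow. Set $B_j=B+P_j-Q_j$. For $\alpha<j\le k$, set $B_j=B$.
> 3. For $a\in A$, set $\varphi'(a)=k\varphi(a)+\psi(\text{forward arc of }a)-\psi(\text{backward arc of }a)$.
> 4. Apply $\texttt{Halve}$ $\log_2k$ times to $(B_1,\dots,B_k,\varphi')$ and return the result.

**Lemma 16** (Progress). *Let the input have cost $C$ and let $C^*$ be the minimum cost. Then $\mu\ge C-C^*$, and $\texttt{Phase}$ returns a solution of cost at most $C-\mu/k$.*

*Proof.* The flow in $H_j$ is integral and is conserved at internal nodes. It decomposes into cycles and arc-disjoint paths with start set $P_j$ and end set $Q_j$. So $B_j$ is a basis. The capacities ensure $0\le\varphi'\le kc$. Lines 2 and 3 therefore define a $k$-solution.

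A unit that enters $H_j$ at $p$ becomes one more unit absorbed at $\pi(p)$. A unit that leaves $H_j$ at $q$ becomes one fewer unit absorbed at $\pi(q)$. By conservation of $\psi$ at $u$, the excess of the $k$-solution at $u$ is
$$k\,\mathrm{ex}(u)-\psi(\sigma,u)+\psi(u,\tau).$$
By the capacities at $\sigma$ and $\tau$, no excess changes sign. So the $k$-solution has cost $kC-\mu$. By Lemma 9, the output has cost at most $C-\mu/k$.

It remains to bound $\mu$ from below. Take a minimum cut, let $Z$ be the set of nodes of $U$ on its source side, and put $X=\pi^{-1}(Z)$. Define
$$\mathrm{res}(Z)=\sum_{a\text{ leaving }Z}(c(a)-\varphi(a))+\sum_{a\text{ entering }Z}\varphi(a).$$
Every path in $H_j$ from $X-B$ to $B-X$ crosses the cut, so at least $\nu_{H_j}(X)$ arcs of $H_j$ are cut. Using the cover inequality and $k\ge1$, we get
$$\mu\ \ge\ \mathrm{ex}^+(U-Z)+\mathrm{ex}^-(Z)+\mathrm{res}(Z)+h_B(X).\tag{2}$$

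Let $(B^*,\varphi^*)$ be an optimal solution, with excess vector $\mathrm{ex}^*$. We have $|B^*\cap X|-|B\cap X|\le h_B(X)$. The net outflow of $\varphi^*$ from $Z$ exceeds that of $\varphi$ by at most $\mathrm{res}(Z)$. Hence
$$C^*\ \ge\ \mathrm{ex}^*(Z)\ \ge\ \mathrm{ex}(Z)-h_B(X)-\mathrm{res}(Z).$$
On the other hand,
$$C=\mathrm{ex}^+(U-Z)+\mathrm{ex}(Z)+\mathrm{ex}^-(Z).$$
Subtracting and applying (2) gives $C-C^*\le\mu$. ∎

**Theorem 17** (Matroid Flow). *Consider an instance whose matroid is graph-based. Let $s=|U|+|A|+|E|$, and suppose the supplies and capacities are polynomially bounded in $s$. An optimal solution can be found with $O(\log^2s)$ maximum flow computations in networks with $O(s\log s)$ arcs, and $\tilde O(s)$ further time. The total time is $s^{1+o(1)}$.*

*Proof.* Start with any basis and $\varphi=0$. Repeat $\texttt{Phase}$, with the cover from Corollary 15, until $\mu=0$.

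By Lemma 16, $\mu=0$ exactly when the current solution is optimal. Each phase multiplies the gap $C-C^*$ by at most $1-1/k$, where $k=O(\log s)$. The gap is an integer and is initially $s^{O(1)}$, so there are $O(\log^2s)$ phases.

In one phase, the calls to $\texttt{Halve}$ process $k-1$ pairs of bases in total. They take $\tilde O(s)$ time by Lemmas 8 and 9. Fact 5 bounds the time for the flows. ∎

### 6.2 Graphic and Cographic Matroid Intersection

*Proof of Theorem 1.* The matroid $\mathcal M_1\oplus\mathcal M_2^*$ is graph-based, and the intersection instance has size $O(n)$. Theorem 17 finds an optimal basis $B=(F_1,V-F_2)$. By (1), $F_1\cap F_2$ is a largest common independent set.

For the minimizer, take the set $Z\subseteq V$ from a minimum cut in the last phase. There $\mu=0$, so every term on the right of (2) vanishes.

The two excess terms give $F_2-F_1\subseteq Z$ and $F_1-F_2\subseteq V-Z$. By Fact 4(2), the last term gives
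$$\mathsf{rank}_1(Z)=|F_1\cap Z|\qquad\text{and}\qquad\mathsf{rank}_2(V-Z)=|F_2-Z|.$$
Together these yield
$$\mathsf{rank}_1(Z)+\mathsf{rank}_2(V-Z)=|F_1\cap F_2|.$$
For any set in place of $Z$, the left side is at least the size of every common independent set. So $Z$ is a minimizer. ∎

### 6.3 Matroids Presented by Networks

*Proof of Theorem 2.* For $i=1,2$, let the $i$-th presentation have digraph $N_i$ and graph-based matroid $\mathcal K_i$ on $S_i$. We may cap every capacity at $s$.

Take $N_1$ and a disjoint copy of $N_2$ with all arcs reversed. For each $v\in V$, add a *middle arc* of capacity one from its node in $N_1$ to its node in $N_2$. Use the matroid $\mathcal K_1^*\oplus\mathcal K_2$, with each element attached to its own node. Let $b=1$ on $S_1$ and $b=0$ elsewhere.

A basis now amounts to a basis $F_1$ of $\mathcal K_1$, whose nodes each supply one unit, and a basis $F_2$ of $\mathcal K_2$, whose nodes each absorb one unit. Write $\rho=\mathsf{rank}(\mathcal K_1)$.

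A common independent set $I$ gives a solution of cost $\rho-|I|$. Indeed, join its two flows through the middle arcs of $I$, and extend the two independent sets they use to bases. So the minimum cost is at most $\rho-r$.

Conversely, consider a solution of cost $C$. Treat negative excess as additional supply and positive excess as additional demand, and decompose the flow into unit paths and cycles. Of the $\rho$ units supplied by $F_1$, at most $C$ end in positive excess. So at least $\rho-C$ units travel from distinct nodes of $F_1$ to distinct nodes of $F_2$.

Compute an optimal solution by Theorem 17. Then compute one more integral maximum flow, from $F_1$ to $F_2$, with unit supplies and demands. Its value is at least $r$.

All middle arcs point from $N_1$ to $N_2$, so the number of middle arcs used equals the value of this flow. Let $I$ be the corresponding set of elements. The two halves of the flow show that $I$ is independent in both matroids, and $|I|\ge r$. ∎
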